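\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The smoothness threshold]{The smoothness threshold for the absolutely continuous
spectrum of quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper determines how smooth a quasi-periodic potential must be if it is to be
guaranteed some absolutely continuous spectrum. For almost every vector of $\nu+1$
frequencies, every $C^{\gamma}$ sampling function with $\gamma>\nu$ produces such spectrum,
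while a generic one with $\gamma<\nu$ produces none. Discrete operators with $\nu$
frequencies and small potentials have the same threshold.

Generic absence of absolutely continuous spectrum was known in the space of continuous
functions. Our proof starts from Remling's theorem that the limit points of a potential are
reflectionless. We show that if the absolutely continuous spectrum were stable, a
quantitative version of this property would improve itself until it became false.
\end{abstract}
\maketitle

\section{Introduction}
We study the quasi-periodic Schr\"odinger operators
\begin{equation}
\label{H}
H=-\frac{d^2}{dx^2}+f(\theta+x\alpha)
\end{equation}
on $L_2(\R)$. Here $f$ is a real function on $\T^{\nu+1}=\R^{\nu+1}/\Z^{\nu+1}$, with
$\nu\ge1$, and $\alpha\in\R^{\nu+1}$. If $f$ is analytic and $\alpha$ is Diophantine, then
$H$ has absolutely continuous spectrum at high energies, by the theorem of Dinaburg and
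Sinai \cite{DS}; see also \cite{El}. If $f$ is only continuous, there typically is none
\cite{AD,DL}. Our aim is to locate the transition in the scale of H\"older spaces
$C^{\gamma}$. (For integer $\gamma$, this is the space of $\gamma$ times continuously
differentiable functions.)

The main tool is Remling's theorem \cite{R1,R2}, which builds on work of Breimesser and
Pearson \cite{BP}: the $\omega$ limit points of a potential under the shift are
reflectionless on the essential support $\Sigma_{ac}$ of the absolutely continuous spectrum.
For such a potential, the left half line predicts the $m$ function of the right half line.
This is the source of the Oracle Theorem of \cite{R1,R2}. That theorem comes without a rate,
so it does not by itself restrict a H\"older continuous $f$. We will extract a rate from the
assumption that $\Sigma_{ac}$ survives small perturbations of $f$, and then show that the
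rate is impossibly good. The outcome is Theorem \ref{T4.1}, our basic result.

Call $\alpha\in\R^{\nu+1}$ of \textit{Roth type} if for every $\tau>\nu$ there is a $c>0$ with
\begin{equation}
\label{roth}
|k\cdot\alpha|\ge c|k|^{-\tau}\qquad (k\in\Z^{\nu+1},\ k\ne0).
\end{equation}
Almost every $\alpha$ has this property, and so does every algebraic vector with rationally
independent components \cite{Sch}.

\begin{Theorem}
\label{T1.1}
Let $\alpha\in\R^{\nu+1}$ be of Roth type.\\
(a) If $0<\gamma<\nu$, then the functions $f$ for which \eqref{H} has purely singular
spectrum for all $\theta$ form a dense $G_{\delta}$ subset of $C^{\gamma}(\T^{\nu+1})$.\\
(b) If $\gamma>\nu$, then for all $f\in C^{\gamma}(\T^{\nu+1})$ and all $\theta$, the
operator \eqref{H} has absolutely continuous spectrum in every half line $(E_0,\infty)$.
\end{Theorem}

Part (a) is the main point. Damanik and Lenz \cite{DL} proved it for the space of continuous
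functions, following the treatment of the discrete case by Avila and Damanik \cite{AD}; see
\cite{AD2} for recent work on generic spectral types. The proofs in \cite{AD,DL} pass
through discontinuous sampling functions (compare \cite{DK}), which cannot be approached
with bounded H\"older norms. I know of no earlier version of (a) for any $\gamma>0$. By
Kotani theory \cite{Ko}, the conclusion can also be stated as positivity of the Lyapunov
exponent at almost every energy.

Part (b) is included to show that (a) is sharp. Finitely differentiable potentials have been
treated before, with stronger conclusions but many more derivatives; see \cite{Cai} for the
discrete case and \cite{WY} for recent related work. The proof of (b) uses only standard KAM
technique \cite{Ru,Sal}. I give it because I have no reference with this exponent.

Our second application concerns the discrete operators
\begin{equation}
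\label{Hd}
(Hu)(n)=-u(n+1)-u(n-1)+f(\theta+n\alpha)u(n),
\end{equation}
where $f$ is now a function on $\T^{\nu}$. Small potentials take over the role of high energies.

\begin{Theorem}
\label{T1.2}
Let $\alpha\in\R^{\nu}$, and suppose that $(1,\alpha)$ is of Roth type.\\
(a) If $0<\gamma<\nu$, then the functions $f$ for which \eqref{Hd} has purely singular
spectrum for all $\theta$ form a dense $G_{\delta}$ subset of $C^{\gamma}(\T^{\nu})$.\\
(b) If $\gamma>\nu$ and $\|f\|_{C^{\gamma}}$ is sufficiently small, then \eqref{Hd} has some
absolutely continuous spectrum for all $\theta$.
\end{Theorem}

So, for one frequency, the transition takes place at Lipschitz regularity. The borderline
case $\gamma=\nu$ is not decided here, in either theorem.

The number $\nu$ enters as follows. The passes of an orbit segment of length $N$ stay about
$N^{-1/\nu}$ apart. We can therefore add a step of height $\eta$ to the potential on this
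segment at a cost of about $\eta N^{\gamma/\nu}$ in $C^{\gamma}$. Such a step is felt by the
solutions after a distance $1/\eta$. If $\gamma<\nu$, we can afford an $N$ that is larger
than $1/\eta$ by a power of $\eta$.

\section{Reflectionless potentials}
We will need the equation $u''+Wu=0$ for bounded complex $W$; the Schr\"odinger equation is
the case $W=z-V$. The transfer matrix $T(y,x)$ sends $(u'(x),u(x))^t$ to $(u'(y),u(y))^t$,
and it acts on $w=u'/u$ as a linear fractional transformation. On the closed upper half
plane $\overline{\C^+}$, including $\infty$, put
\[
h(w)=\frac{1}{w+i},\qquad d(v,w)=|h(v)-h(w)|.
\]
Then $|h|\le1$, $d\le 1$, and $d$ is equivalent to the spherical metric. We write $P_w$ for
the harmonic measure of $\C^+$ at $w$, and $|A|$ for Lebesgue measure. The constants $c,C>0$
may change from line to line. They are uniform as long as $\|f\|_{\infty}$ and the energy
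stay bounded.

\begin{Lemma}
\label{L2.1}
If $\im W\ge0$ on $[0,L]$, then $T(0,L)$ maps $\overline{\C^+}$ into itself. If
$\im W\ge\eta$ there, with $0<\eta\le1$, then the image has $d$ diameter at most
$C\eta^{-1}e^{-c\eta L}$. Here $c,C$ depend only on a bound for $|W|$.
\end{Lemma}
\begin{proof}
The first claim follows from $(\im u'\overline{u})'=-|u|^2\im W$. We also have
$\int_0^1|u|^2\ge c(|u(0)|^2+|u'(0)|^2)$. So if $\im W\ge\eta$, the transfer matrix across a
unit interval maps $\overline{\C^+}$ into $\{\im w\ge c\eta(1+|w|^2)\}$. In the variable
$\zeta=(w-i)/(w+i)=1-2ih(w)$, it maps the closed unit disk into $\{|\zeta|\le1-c\eta\}$.
This set has hyperbolic diameter $O(1/\eta)$. By the Schwarz-Pick Lemma, each further unit
interval contracts hyperbolic distances by the factor $1-c\eta$.
\end{proof}

There is a mirror version for $T(0,-L)$, in which $\im W\le0$ or $\im W\le-\eta$ on
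$[-L,0]$. Now let $f$ be continuous, $V(x)=f(\theta+x\alpha)$, and $z\in\C^+$. Define
\begin{equation}
\label{defM}
\begin{aligned}
M_+(f,\theta,z)&=\lim_{L\to\infty}T(0,L)i &&\text{for }W=z-V,\\
M_-(f,\theta,z)&=\lim_{L\to\infty}T(0,-L)i &&\text{for }W=\overline z-V.
\end{aligned}
\end{equation}
In terms of the Titchmarsh-Weyl functions of the two half lines, $M_+=m_+$ and
$M_-=-\overline{m_-}$. Both take values in $\C^+$ and are continuous in $(f,\theta,z)$. For
$z=i$ and bounded $\|f\|_\infty$, they stay in a compact subset of $\C^+$. Replacing
$\theta$ by $\theta+x\alpha$ amounts to applying the respective matrix $T(x,0)$.

The next lemma says that a long imaginary step in the potential has almost the same effect
as a change of the spectral parameter. It, too, has a mirror version, for $M_-$.

\begin{Lemma}
\label{L2.2}
Let $0\le\eta_1<\eta\le1$, $L\ge1$, $0<r<1/2$, and let $\chi:[0,L]\to[0,1]$ be equal to $1$
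on $[r,L-r]$. If $W=E+i\eta_1+i(\eta-\eta_1)\chi-V$, then for all $w\in\overline{\C^+}$,
\[
d\bigl(T(0,L)w,M_+(f,\theta,E+i\eta)\bigr)\le C\bigl(\eta r+\eta^{-1}e^{-c\eta L}\bigr).
\]
\end{Lemma}
\begin{proof}
On $[r,L-r]$ we have $W=E+i\eta-V$. Hence $T(r,L)w$ and $M_+(f,\theta+r\alpha,E+i\eta)$ both
lie in $T(r,L-r)\overline{\C^+}$, and Lemma \ref{L2.1} bounds their distance. The two
matrices that carry these points from $r$ to $0$ are bounded and differ by $O(\eta r)$.
\end{proof}

A potential is \textit{reflectionless} on $A\subset\R$ if the boundary values satisfy
$m_+(E)=-\overline{m_-(E)}$, that is, $M_+(E)=M_-(E)$, for almost every $E\in A$. The
Herglotz function $m_++m_-$ has non-zero boundary values almost everywhere, so this forces
$\im m_{\pm}>0$ almost everywhere on $A$. We use the following special case of
\cite[Theorem 4.1]{R1}.

\begin{Theorem}[Remling]
\label{TR}
Let $V$ be a bounded potential on $(0,\infty)$, and let $\Sigma_{ac}=\{E:\im m_+(E)>0\}$.
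If $x_n\to\infty$ and $V(x_n+\cdot)$ converges locally uniformly on $\R$, then the limit is
reflectionless on $\Sigma_{ac}$.
\end{Theorem}

Assume from now on that the components of $\alpha$ are rationally independent. Then each of
the potentials $f(\theta+x\alpha)$ is a limit point of each of the others, in both
directions. So, up to null sets, $\Sigma_{ac}$ depends neither on $\theta$ nor on the choice
of half line. We denote this set by $\Sigma(f)$. Moreover, the potential is reflectionless
on $\Sigma(f)$ for \textit{every} $\theta$. (For ergodic families, these facts have their
origin in \cite{Ko,LS}.) We need every $\theta$ because our perturbations will be tailored
to a single orbit. The spectrum of $H$ is purely singular on an interval $I$ precisely if
$|\Sigma(f)\cap I|=0$.

Here are two consequences. The first is of a kind familiar from Kotani theory. The second is
a version of the semicontinuity used in \cite{AD,DL}; see also \cite{R3}.

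\begin{Proposition}
\label{P2.4}
Let $I$ be a bounded interval.\\
(a) For all $\theta$ and $x$, the transfer matrices for $W=E-V$ satisfy
\[
\int_{\Sigma(f)\cap I}\|T(x,0)\|\,dE\le C,
\]
where $C$ depends only on $I$ and a bound for $\|f\|_{\infty}$.\\
(b) If $f_n\to f$ uniformly, then $|(\Sigma(f_n)\cap I)\setminus\Sigma(f)|\to0$.
\end{Proposition}
\begin{proof}
(a) The function
\[
-\frac{1}{m_++m_-}+\frac{m_+m_-}{m_++m_-}
\]
is a sum of two Herglotz functions and is uniformly bounded at $z=i$. Almost everywhere on
$\Sigma(f)$, it equals $iQ/2$, where $Q(\theta,E)=(1+|m_+|^2)/\im m_+$. Therefore
$\int_{\Sigma(f)\cap I}Q\,dE\le C$ for all $\theta$. A matrix $B(\theta)\in SL(2,\R)$ that
sends $i$ to $M_+(f,\theta,E)$ has $\|B^{\pm1}\|^2\le Q$. Since
$B(\theta+x\alpha)^{-1}T(x,0)B(\theta)$ fixes $i$, it is a rotation. Thus
$\|T(x,0)\|^2\le Q(\theta,E)Q(\theta+x\alpha,E)$, and the Cauchy-Schwarz inequality gives
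the claim.

(b) Fix $\theta$, and consider the total variation distance
$v_f(z)=\|P_{M_+(z)}-P_{M_-(z)}\|$. This is the supremum of the harmonic functions
$\int\varphi\,d(P_{M_+(z)}-P_{M_-(z)})$, taken over real $\varphi$ with $|\varphi|\le1$.
They are bounded by $2$ and have boundary values $0$ almost everywhere on $\Sigma(f)$. So
$v_f(z)\le2-2P_z(\Sigma(f))$.

Apply this to $f_n$, and let $\psi$ be a weak $*$ limit point of the indicator functions of
the sets $\Sigma(f_n)$. We obtain $v_f(z)\le2-2\int\psi\,dP_z$. For almost every
$E\notin\Sigma(f)$, the boundary values $M_{\pm}(f,\theta,E)$ are real and distinct, so
$v_f(E+i\eta)\to2$ as $\eta\to0$. Hence $\psi=0$ almost everywhere off $\Sigma(f)$.
\end{proof}

\section{Perturbations along an orbit}
In this section and the next, we assume that for some $s\ge1/\nu$,
\begin{equation}
\label{sim}
\dist(k,\R\alpha)\ge c|k|^{-s}\qquad(k\in\Z^{\nu+1},\ k\neq0).
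\end{equation}
If $\alpha$ is of Roth type, this holds for every $s>1/\nu$, by Khintchine's transference
principle \cite[Chapter IV]{Sch}. By a \textit{section} of radius $r$ we mean a
$\nu$-dimensional disk
\[
D(\theta_0,r)=\{\theta_0+y: y\perp\alpha,\ |y|\le r\}\subset\T^{\nu+1}.
\]

\begin{Lemma}
\label{L3.1}
There is a $c_0\in(0,1/4)$ such that the following holds for all $\theta_0$ and $N\ge1$,
with $r=c_0N^{-s}$.\\
(a) The map $(y,x)\mapsto\theta_0+y+x\alpha$ is injective on the set where $y\perp\alpha$,
$|y|\le3r$, $|x|\le3N$.\\
(b) Let $J_1,\ldots,J_n\subset[-N,N]$ be non-overlapping intervals of lengths at least $1$.
There are smooth functions $g_j:\T^{\nu+1}\to[0,1]$ with
\begin{equation}
\label{cost}
\Bigl\|\sum\xi_jg_j\Bigr\|_{C^{\gamma}}\le CN^{s\gamma}\max|\xi_j|
\qquad(\xi_j\in\R)
\end{equation}
such that $g_j(\theta+x\alpha)=\chi_j(x)$ for $\theta\in D(\theta_0,r)$, $|x|\le N$. Here
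$\chi_j=0$ off $J_j$, and $\chi_j=1$ at the points of $J_j$ that are at least $r$ away from
its endpoints. The constant $C$ depends only on $\alpha,s,\gamma$.
\end{Lemma}
\begin{proof}
Two points with the same image would give a $k\neq0$ with $|k|\le CN$ and
$\dist(k,\R\alpha)\le6r$. For small $c_0$, this contradicts \eqref{sim}.

For (b), fix a smooth $\varphi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on
$[2,\infty)$. Choose $\chi_j$ as described, with $0\le\chi_j\le 1$ and
$|\chi_j^{(p)}|\le C_pr^{-p}$. Put $g_j=\varphi(|y|/r)\chi_j(x)$ in the coordinates from
(a), and $g_j=0$ elsewhere. The supports do not overlap, so the derivatives of order $p$ of
$\sum\xi_jg_j$ are $O(r^{-p}\max|\xi_j|)$. Interpolation gives \eqref{cost}.
\end{proof}

We will choose the heights $\xi_j$ at random. The following lemma says that a product of
independent matrices can only stay bounded if most factors nearly respect a non-random
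sequence of measures. The use of the unitary representation in its proof goes back to
Furstenberg \cite{Fu}; see also \cite{SVW}.

\begin{Lemma}
\label{L3.2}
Let $X_1,\ldots,X_n\in SL(2,\R)$ be independent random matrices, and suppose that
$\|X_n\cdots X_1\|\le R$ with probability at least $1/2$. Then there are non-random positive
measures $\mu_0,\ldots,\mu_n$ on $\R$, with total masses between $1/(4R^2)$ and $1$, such that
\[
\sum_{j=1}^n\bigl(\Ex\|(X_j)_*\mu_{j-1}-\mu_j\|\bigr)^2\le4.
\]
\end{Lemma}
\begin{proof}
The operators $(U(X)u)(t)=|(X^{-1})'(t)|^{1/2}u(X^{-1}t)$ form a unitary representation on
$L_2(\R)$, and $(U(X)u)^2\,dt=X_*(u^2\,dt)$. Let $u_0=(\pi(1+t^2))^{-1/2}$. Put
$u_j=\Ex\,U(X_j)u_{j-1}$ and $d\mu_j=u_j^2\,dt$. Then
\begin{equation}
\label{var}
\Ex\|U(X_j)u_{j-1}-u_j\|_2^2=\|u_{j-1}\|_2^2-\|u_j\|_2^2 .
\end{equation}
In particular, the norms decrease from $\|u_0\|_2=1$. By independence,
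$u_n=\Ex\,U(X_n\cdots X_1)u_0$. Since $U(X)u_0\ge\|X\|^{-1}u_0$ pointwise, we have
$\|u_n\|_2\ge1/(2R)$. Now sum \eqref{var} over $j$, and use that
$\|u^2-v^2\|_1\le2\|u-v\|_2$ on the unit ball.
\end{proof}

\section{The basic result and its proof}
\begin{Theorem}
\label{T4.1}
Let $\alpha$ have rationally independent components and satisfy \eqref{sim}, and let
$0<\gamma<1/(\nu s^2)$. Then, for every $f_0\in C^{\gamma}$ and every bounded Borel set $A$
of positive measure,
\[
\limsup_{\|f-f_0\|_{C^{\gamma}}\to0}|A\setminus\Sigma(f)|>0 .
\]
\end{Theorem}

Let us first see how this gives the generic statement. The category argument follows \cite{AD}.

\begin{proof}[Proof of Theorem \ref{T1.1}(a)]
As $\gamma<\nu$, we can pick $s>1/\nu$ with $\gamma<1/(\nu s^2)$. Let $I=[-n,n]$. By
Proposition \ref{P2.4}(b), the function $f\mapsto|\Sigma(f)\cap I|$ is upper semicontinuous
on $C^{\gamma}$. So its zeros form a $G_{\delta}$ set, and its points of continuity are
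dense. If $f_0$ is a point of continuity and $A=\Sigma(f_0)\cap I$, then
\[
|A\setminus\Sigma(f)|=|A|-|\Sigma(f)\cap I|+|(\Sigma(f)\cap I)\setminus\Sigma(f_0)|\to0
\]
as $f\to f_0$. Theorem \ref{T4.1} now shows that $|A|=0$. Thus the zeros form a dense
$G_{\delta}$ set, and it remains to intersect over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4.1}]
Suppose, to the contrary, that
\begin{equation}
\label{stable}
|A\setminus\Sigma(f)|\to0\qquad\text{as }f\to f_0\text{ in }C^{\gamma}.
\end{equation}
Fix $\epsilon\in(0,1)$ so small that
\begin{equation}
\label{eps}
s\gamma\bigl(2\epsilon+(1+\epsilon)^2s\nu\bigr)<1-\epsilon,
\end{equation}
and put
\[
\ell(\eta)=\eta^{-1-\epsilon},\qquad r(\eta)=c_0\ell(\eta)^{-s}.
\]
For $L\ge\ell(\eta)$, the exponential terms in Lemmas \ref{L2.1} and \ref{L2.2} are smaller
than any power of $\eta$.

We measure the failure of the reflectionless condition at complex energies by
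\[
\Delta(f,\theta,z)=d\bigl(M_+(f,\theta,z),M_-(f,\theta,z)\bigr).
\]
For a section $D$, let ${\mathbb P}_D$ be the normalized Lebesgue measure on the pairs
$(\theta,E)\in D\times A$. Call an exponent $\beta>0$ \textit{admissible} if
\begin{equation}
\label{adm}
\sup_D{\mathbb P}_D\bigl(\Delta(f,\theta,E+i\eta)>\eta^{\beta}\bigr)\to0
\qquad\text{as }(f,\eta)\to(f_0,0),
\end{equation}
where $D$ runs over the sections of radius $r(\eta)$. It is important that this is a joint
limit, with no relation imposed between $\eta$ and $\|f-f_0\|_{C^{\gamma}}$. Below, $o(1)$
always refers to this limit and is uniform in everything else.

The proof has three steps: some exponent is admissible, admissible exponents can be
increased beyond $1$, and no exponent larger than $1$ is admissible.

\textit{Step 1: The exponent $\epsilon/9$ is admissible.}
Write $\ell=\ell(\eta)$, $r=r(\eta)$, $z=E+i\eta$, and let
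\[
K=\lceil\eta^{-\epsilon}\rceil,\qquad N=\eta^{-2\epsilon}r^{-\nu},\qquad R=\eta^{-\epsilon/16}.
\]
Let $D$ be a section of radius $r$. For $\theta\in D$, denote by $0<x_1<x_2<\ldots$ the
times at which $\theta+x\alpha$ returns to $D$. By Lemma \ref{L3.1}(a), each return takes
longer than $3\ell$. The first return map preserves the measure on $D$, so each point
$\theta+x_j\alpha$ is uniformly distributed on $D$ if $\theta$ is. The orbit segments up to
the first return are disjoint, and comparing volumes shows that the mean of $x_1$ is at most
$Cr^{-\nu}$. So the mean of $x_K$ is at most $CKr^{-\nu}$. Since also $\ell\le Cr^{-\nu}$,
we have $x_K+\ell\le N$ except on a fraction $o(1)$ of $D$. Fix such a $\theta$.

Apply Lemma \ref{L3.1}(b) with center $\theta$, length $N$, and the $2K$ intervals
\[
J_j^-=[x_j-\ell,x_j],\qquad J_j^+=[x_j,x_j+\ell]\qquad(1\le j\le K).
\]
Call the resulting functions $g_j^{\pm}$. Let $\xi_j^{\pm}$ be independent random variables,
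each with the Cauchy distribution $P_{i\eta}$ conditioned on $|\xi|\le\eta^{1-\epsilon}$.
This distribution differs from $P_{i\eta}$ by $O(\eta^{\epsilon})$ in total variation. Put
$f_{\xi}=f-\sum_{j,\pm}\xi_j^{\pm}g_j^{\pm}$. By \eqref{cost} and \eqref{eps},
\[
\|f_{\xi}-f\|_{C^{\gamma}}\le C\eta^{1-\epsilon}N^{s\gamma}\to0 .
\]
Let $T_{\xi}$ be the transfer matrix from $0$ to $x_K+\ell$ for the potential
$f_{\xi}(\theta+x\alpha)$, at the real energy $E$. Proposition \ref{P2.4}(a) and
\eqref{stable} show that for every $\xi$,
\[
|\{E\in A:\|T_{\xi}\|>R\}|\le|A\setminus\Sigma(f_{\xi})|+C/R=o(1).
\]
By Fubini's Theorem, for all $E\in A$ outside a set of measure $o(1)$, we have
$\|T_{\xi}\|\le R$ with probability at least $1/2$. Fix such an $E$.

The matrix $T_{\xi}$ is the product of the independent transfer matrices across the
intervals $J_j^{\pm}$ and of non-random matrices across the gaps. So Lemma \ref{L3.2}
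applies, and it attaches a measure to each endpoint of these intervals. Given $j$, let
$\mu^-,\mu,\mu^+$ be the measures at $x_j-\ell$, $x_j$, $x_j+\ell$. Let
$X_{\pm}=X_{\pm}(\xi_j^{\pm})$ be the transfer matrix from $x_j\pm\ell$ to $x_j$. Total
variation is invariant under bijections, so for all but at most $4K^{1/2}$ values of $j$,
\begin{equation}
\label{inv}
\Ex\|(X_{\pm})_*\mu^{\pm}-\mu\|\le K^{-1/4}\qquad\text{for both signs.}
\end{equation}

Consider such a $j$, and abbreviate $M_{\pm}=M_{\pm}(f,\theta+x_j\alpha,z)$. We now use
that, as in Lloyd's model \cite{Ll}, a Cauchy average moves the energy off the real line.
On $J_j^+$, we have $W=E-V+\xi\chi$, where $V$ is the potential of $f$, $\xi=\xi_j^+$, and
$\chi$ is the cutoff from Lemma \ref{L3.1}. For $t\in\R$, the function
$\xi\mapsto h(X_+(\xi)t)$ is holomorphic and bounded by $1$ on $\im\xi\ge0$, by Lemma
\ref{L2.1}. Its integral against $P_{i\eta}$ is therefore its value at $i\eta$. Lemma
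\ref{L2.2}, with $\eta_1=0$, identifies this value. We obtain, uniformly in $t$,
\[
\Ex\,h(X_+t)=h(M_+)+O(\eta^{\epsilon}).
\]
In the same way, working in $\im\xi\le0$, we find that
$\Ex\,h(X_-t)=h(M_-)+O(\eta^{\epsilon})$. Integrate these relations against $\mu^{\pm}$ and
use \eqref{inv}. This gives
\[
\Bigl|\int\bigl(h(t)-h(M_{\pm})\bigr)\,d\mu(t)\Bigr|\le K^{-1/4}+C\eta^{\epsilon}.
\]
Since $\mu(\R)\ge1/(4R^2)$, subtracting yields
\[
\Delta(f,\theta+x_j\alpha,z)\le CR^2\eta^{\epsilon/4}=C\eta^{\epsilon/8}.
\]

We have shown that
\[
\frac1K\sum_{j=1}^K{\mathbb P}_D\bigl(\Delta(f,\theta+x_j\alpha,E+i\eta)>\eta^{\epsilon/9}\bigr)=o(1).
\]
Each term of this sum equals the probability in \eqref{adm} with $\beta=\epsilon/9$, because
the return map preserves measure. This completes Step 1.

\textit{Step 2: If $\beta$ is admissible, then so is every positive
$\beta'<\min\{(1+\epsilon)\beta,1+s\}$.}
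Given $\eta$, let
\[
\eta_1=\eta^{1+\epsilon},\quad \ell_1=\ell(\eta_1),\quad r_1=r(\eta_1),\quad
z=E+i\eta,\quad z_1=E+i\eta_1 .
\]
Let $D=D(\theta_0,r_1)$. Let $g$ be the function from Lemma \ref{L3.1}(b) for $N=\ell_1$ and
the single interval $[0,\ell_1]$. For real $\xi$ with $|\xi|\le\eta^{1-\epsilon}$,
\[
\|\xi g\|_{C^{\gamma}}\le C\eta^{1-\epsilon-(1+\epsilon)^2s\gamma}\to0,
\]
by \eqref{eps} and $s\nu\ge1$. So \eqref{adm} applies to the pair $(f-\xi g,\eta_1)$,
uniformly in these $\xi$.

For $\theta\in D$, the potentials of $f$ and $f-\xi g$ agree on $[-\ell_1,0]$. By Lemma
\ref{L2.1}, their functions $M_-$ at $z_1$ are closer than any power of $\eta$. In other
words, the left half line makes the same prediction for $M_+$, whatever the height of the
step on the right. Define
\[
F(\xi)=h\bigl(M_+(f-\xi g,\theta,z_1)\bigr)-h\bigl(M_-(f,\theta,z_1)\bigr).
\]
For each $\xi$ as above, we conclude that
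\begin{equation}
\label{Fsmall}
|F(\xi)|\le2\eta_1^{\beta}
\end{equation}
with ${\mathbb P}_D$ probability $1-o(1)$. Put $\xi_0=i(\eta-\eta_1)$, and note that
$P_{\xi_0}(|\xi|>\eta^{1-\epsilon})=O(\eta^{\epsilon})$. By Fubini's Theorem and Chebyshev's
inequality, for $(\theta,E)$ outside a set of probability $o(1)$, the bound \eqref{Fsmall}
holds on a set of real $\xi$ of $P_{\xi_0}$ measure $1-o(1)$.

Since $g\ge0$, formula \eqref{defM} continues to define $M_+(f-\xi g,\theta,z_1)$ for
$\im\xi\ge0$. Indeed, we then have $\im W\ge\eta_1$, so the limit is locally uniform in $\xi$
by Lemma \ref{L2.1}. Thus $F$ is continuous on $\im\xi\ge0$, holomorphic in the interior,
and bounded by $1$. For the pairs $(\theta,E)$ just described, it follows that
\[
\ln|F(\xi_0)|\le\int\ln|F|\,dP_{\xi_0}\le(1-o(1))\ln(2\eta_1^{\beta}).
\]
On the other hand, Lemma \ref{L2.2} with $L=\ell_1$ and $r=r_1\le\eta^s$ says that
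\[
d\bigl(M_+(f-\xi_0g,\theta,z_1),M_+(f,\theta,z)\bigr)\le C\eta^{1+s}.
\]
So, with probability $1-o(1)$,
\[
d\bigl(M_+(f,\theta,z),M_-(f,\theta,z_1)\bigr)\le\eta^{\beta'}/3 .
\]
The mirror argument, with the step on $[-\ell_1,0]$ and $\im\xi\le 0$, gives the same bound
on $d(M_-(f,\theta,z),M_+(f,\theta,z_1))$. Finally, \eqref{adm} for $(f,\eta_1)$ shows that
$\Delta(f,\theta,z_1)\le\eta^{\beta'}/3$ with probability $1-o(1)$. By the triangle
inequality,
\[
{\mathbb P}_D\bigl(\Delta(f,\theta,z)>\eta^{\beta'}\bigr)=o(1).
\]
This holds uniformly over the sections of radius $r_1$. A section of the larger radius
$r(\eta)$ can be covered by $C(r(\eta)/r_1)^{\nu}$ of these, so $\beta'$ is admissible.

\textit{Step 3: The contradiction.}
By Step 1 and finitely many applications of Step 2, some $\beta>1$ is admissible. Put
$b=\eta^{(\beta-1)/2}$ and $\Lambda=\ln(1/\eta)$.

If $m$ is a Herglotz function, then $\operatorname{Re}\sqrt{-im}$ is a positive harmonic
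function that dominates $|m/2|^{1/2}$. This gives Kolmogorov's bound
\begin{equation}
\label{kol}
\int_A|m(E+i\eta)|^{1/2}\,dE\le C|m(i)|^{1/2}\qquad(0<\eta\le1).
\end{equation}
Apply this to $m_{\pm}$, and apply \eqref{adm}, with $f=f_0$, to a section $D$ and to
$D+b\alpha$. For all small $\eta$, we find a pair $(\theta,E)$ for which the functions
$M_{\pm}(x)=M_{\pm}(f_0,\theta+x\alpha,E+i\eta)$ satisfy
\[
|M_{\pm}(0)|\le\Lambda,\qquad d(M_+(x),M_-(x))\le\eta^{\beta}\quad\text{for }x=0\text{ and }x=b.
\]
These functions solve the Riccati equations $M_{\pm}'=V-E\mp i\eta-M_{\pm}^2$. Since
$b\Lambda^2\to0$, we have $|M_{\pm}|\le2\Lambda$ on $[0,b]$. The difference $Y=M_+-M_-$ solves
\[
Y'=-2i\eta-(M_++M_-)Y,
\]
so $Y(b)=(1+o(1))Y(0)-2i\eta b(1+o(1))$. But $|Y(0)|$ and $|Y(b)|$ are at most
$C\Lambda^2\eta^{\beta}=C\Lambda^2\eta b^2=o(\eta b)$. This is impossible, so
\eqref{stable} is false.
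\end{proof}

\section{Potentials above the threshold}
We now prove Theorem \ref{T1.1}(b). The method is Moser's approximation by analytic
functions, combined with R\"ussmann's estimate for small divisors \cite{Ru}; compare
\cite{Sal}. Fix $\tau\in(\nu,\gamma)$, and let
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

The \textit{rotation number} of a real planar system with quasi-periodic coefficients is the
mean angular velocity of its solutions \cite{JM}. If the coefficient is $aJ+F$, it differs
from $a$ by at most $\|F\|_{\infty}$. It is not changed by a substitution
$y=B(\theta+x\alpha)\widetilde y$ with $B$ homotopic to a constant.

\begin{Lemma}
\label{L5.1}
For every $\kappa>0$, there is a $\delta_0>0$ with the following property. Let
$F:\T^{\nu+1}\to sl(2,\R)$ satisfy $\|F\|_{C^{\gamma}}\le\delta_0$. Suppose that the system
$y'=(\rho J+F(\theta+x\alpha))y$ has rotation number exactly $\rho$, and that
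\begin{equation}
\label{dio}
|\rho-\pi k\cdot\alpha|\ge\kappa(1+|k|)^{-\tau}\qquad(k\in\Z^{\nu+1}).
\end{equation}
Then all solutions are bounded, for all $\theta$.
\end{Lemma}
\begin{proof}
Let $\|\cdot\|_{\sigma}$ be the supremum norm on the strip $\max_i|\im\theta_i|<\sigma$,
where $\sigma\le1$, and let $|k|$ be the $\ell^1$ norm. The derivation
$\mathcal DY=\alpha\cdot\nabla Y-\rho[J,Y]$ is diagonalized by Fourier series. Its
eigenvalues form three families $\lambda_k$, namely $2\pi ik\cdot\alpha$ and
$2i(\pi k\cdot\alpha\pm\rho)$. Its kernel is spanned by the constant $J$.

By \eqref{roth} and \eqref{dio}, the non-zero members of one family with $|k|\le K$ are at
least $cK^{-\tau}$ away from $0$ and from each other. So their inverse squares add up to at
most $CK^{2\tau}$, and hence $\sum|\lambda_k|^{-2}e^{-2\pi|k|\sigma}\le C\sigma^{-2\tau}$.
For analytic $G$, Parseval's identity gives
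$\sum\|\widehat G(k)\|^2e^{4\pi|k|\sigma}\le C\|G\|_{\sigma}^2$. By the Cauchy-Schwarz
inequality, for $sl(2,\R)$ valued $G$ we can solve
\begin{equation}
\label{coh}
\mathcal DY=G-aJ,\qquad|a|\le C\|G\|_{\sigma},\quad
\|Y\|_{\sigma/2}\le C\sigma^{-\tau}\|G\|_{\sigma},
\end{equation}
with $a$ and $Y$ real. We have
$e^{-Y}\mathcal De^Y=\int_0^1e^{-tY}(\mathcal DY)e^{tY}\,dt$. So if $\|Y\|_{\sigma/2}\le1$,
the substitution $e^Y$ turns the coefficient $\rho J+G$ into
\begin{equation}
\label{step}
\begin{gathered}
\rho J+e^{-Y}Ge^Y-e^{-Y}\mathcal De^Y=(\rho+a)J+\widetilde G,\\
\|\widetilde G\|_{\sigma/2}\le C\|Y\|_{\sigma/2}\|G\|_{\sigma}.
\end{gathered}
\end{equation}
The constants do not depend on $\rho$.

Put $\sigma_j=2^{-j}$. By Jackson's Theorem, $F=\sum_{j\ge0}F_j$, where the $F_j$ are
$sl(2,\R)$ valued trigonometric polynomials of degree $O(2^j)$ and
$\|F_j\|_{\sigma_j}\le\delta2^{-j\gamma}$, with $\delta=C\delta_0$. We construct
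substitutions $B_j=e^{Y_0}\cdots e^{Y_{j-1}}$ with $\|B_j^{\pm1}\|_{\sigma_j}\le2$ that turn
$\rho J+F$ into
\begin{equation}
\label{ind}
\rho J+G_j+B_j^{-1}\Bigl(\sum_{i>j}F_i\Bigr)B_j,\qquad
\|G_j\|_{\sigma_j}\le C_1\delta2^{-j\gamma}.
\end{equation}
The constant $C_1$ will depend only on $\gamma$. Start with $B_0=1$, $G_0=F_0$.

Given $G_j$, take $Y_j$ and $a$ from \eqref{coh}. Then
$\|Y_j\|_{\sigma_{j+1}}\le CC_1\delta2^{-j(\gamma-\tau)}$. These bounds are summable. So for
small $\delta$, the bound on $B_{j+1}^{\pm1}$ holds, and \eqref{step} gives
$\|\widetilde G\|_{\sigma_{j+1}}\le\delta2^{-j\gamma}$. The new system still has rotation
number $\rho$. Therefore
\[
|a|\le\|\widetilde G\|_{\infty}+4\sum_{i>j}\|F_i\|_{\infty}\le C_2\delta2^{-j\gamma},
\]
where $C_2$ depends only on $\gamma$. Hence
$G_{j+1}=aJ+\widetilde G+B_{j+1}^{-1}F_{j+1}B_{j+1}$ satisfies \eqref{ind} if we take
$C_1=2^{\gamma}(C_2+5)$.

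The $B_j$ converge uniformly to a continuous $B$, and the coefficients \eqref{ind} converge
uniformly to $\rho J$. So the fundamental matrix of the original system is
$B(\theta+x\alpha)e^{x\rho J}B(\theta)^{-1}$, which is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.1}(b)]
For $E>0$, the vector $y=(u',\sqrt E\,u)^t$ solves a system with coefficient
$\sqrt E\,J+E^{-1/2}f\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Its rotation
number $\rho(E)$ is continuous and non-decreasing, and $d\rho/\pi$ is the density of states
measure \cite{JM}. Since $|\rho(E)-\sqrt E|\le E^{-1/2}\|f\|_{\infty}$, the coefficient has
the form $\rho(E)J+F$ with $\|F\|_{C^{\gamma}}=O(E^{-1/2})$.

There are only $O(K^{\nu})$ vectors $k$ with $|k|\le K$ for which $k\cdot\alpha$ lies in a
given unit interval. As $\tau>\nu$, condition \eqref{dio} thus excludes a set of measure
$O(\kappa)$ from each unit interval of $\rho$ values. Fix $\kappa$ so that this is less than
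$1/2$. For large $E_0$, let $S$ be the set of $E>E_0$ for which $\rho(E)$ satisfies
\eqref{dio}. Then $S$ has positive $d\rho$ measure.

By Lemma \ref{L5.1}, the transfer matrices are bounded for $E\in S$ and all $\theta$. By
subordinacy theory \cite{Gi,Si}, the singular parts of the spectral measures of $H$ give no
weight to such a set. The density of states is an average over $\theta$ of spectral
measures, so these measures cannot all be singular on $(E_0,\infty)$. Hence
$|\Sigma(f)\cap(E_0,\infty)|>0$.
\end{proof}

\section{Discrete operators}
\begin{proof}[Proof of Theorem \ref{T1.2}]
(a) We go through the places where Sections 2--4 used the differential equation or the flow.

The equation is now $u(n+1)+u(n-1)+W(n)u(n)=0$. The transfer matrices act on
$w(n)=u(n+1)/u(n)$ by $w(n)=-W(n)-1/w(n-1)$. So $T(b,a)$ involves the sites $a<n\le b$, and
we read an interval $[a,b]$ as this set of sites. We have
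\[
\im\bigl(u(n+1)\overline{u(n)}\bigr)-\im\bigl(u(n)\overline{u(n-1)}\bigr)=-|u(n)|^2\im W(n).
\]
This proves Lemma \ref{L2.1}, with two consecutive sites in place of a unit interval. Lemma
\ref{L2.2} is only needed with $\chi=1$, when it follows directly from Lemma \ref{L2.1}. We
define $M_{\pm}$ by \eqref{defM}. Then $m_+=M_+$ and $m_-=-\overline{M_-}$ are Herglotz
functions, and being reflectionless again means that $M_+=M_-$. The discrete form of Theorem
\ref{TR} is \cite[Theorem 1.4]{R2}. (The sign in \eqref{Hd} can be removed by
$u(n)\mapsto(-1)^nu(n)$.) The proof of Proposition \ref{P2.4} is unchanged.

Condition \eqref{sim} becomes $\dist(n\alpha,\Z^{\nu})\ge c|n|^{-s}$ for $n\ne0$. Sections
are now balls in $\T^{\nu}$, and the lengths $\ell,N$ are rounded up to integers. The balls
of radius $3r$ about the points $\theta_0+n\alpha$, $|n|\le3N$, are disjoint. So Lemma
\ref{L3.1} holds with
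\[
g_j(\theta)=\sum_{n\in J_j}\varphi\bigl(\dist(\theta,\theta_0+n\alpha)/r\bigr),
\]
and $\chi_j$ is the indicator function of $J_j$. The mean return time to a ball is
$Cr^{-\nu}$, by Kac's Lemma. Steps 1 and 2 now apply word for word.

In Step 3, use the sections $D$ and $D+\alpha$, and apply \eqref{kol} to both $m_{\pm}$ and
$-1/m_{\pm}$. We obtain a pair $(\theta,E)$ with $|M_{\pm}(1)|\le\Lambda$,
$|M_{\pm}(0)|^{-1}\le\Lambda$, and $d(M_+(n),M_-(n))\le\eta^{\beta}$ for $n=0,1$. The
recursion gives
\[
-2i\eta=M_+(1)-M_-(1)+\frac1{M_+(0)}-\frac1{M_-(0)}=O(\Lambda^2\eta^{\beta}),
\]
which is impossible for $\beta>1$. So Theorem \ref{T4.1} holds for \eqref{Hd}, and the
category argument proves (a).

(b) Let $E=-2\cos t$ with $\pi/3\le t\le2\pi/3$. For $f=0$, the one step transfer matrix is
conjugate to $e^{tJ}$ by a uniformly bounded constant matrix. The rotation number $\rho(E)$
is again continuous, and $d\rho/\pi$ is the density of states \cite{DeS}. It satisfies
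$\rho(E)=t+O(\|f\|_{\infty})$. So for small $f$, the values $\rho(E)$ cover
$[5\pi/12,7\pi/12]$, and the conjugated transfer matrix is $Ue^{F(\theta)}$, with
$U=e^{\rho J}$ and $\|F\|_{C^{\gamma}}\le C\|f\|_{C^{\gamma}}$.

Replace \eqref{dio} by $\dist(\rho-\pi k\cdot\alpha,\pi\Z)\ge\kappa(1+|k|)^{-\tau}$ for
$k\in\Z^{\nu}$. This excludes a set of $\rho$ of measure $O(\kappa)$. The operator
$\mathcal DY=U^{-1}Y(\cdot+\alpha)U-Y$ has the eigenvalues $e^{2\pi ik\cdot\alpha}-1$ and
$e^{2i(\pi k\cdot\alpha\pm\rho)}-1$. They are separated as before, so \eqref{coh} holds. In
place of \eqref{step}, we have
\[
e^{-Y(\cdot+\alpha)}Ue^Ge^Y=Ue^{-Y-G+aJ}e^Ge^Y=Ue^{aJ+\widetilde G}.
\]
As an analytic function of $(Y,G,a)$, the remainder $\widetilde G$ has no linear part, and it
vanishes when $G=0$, $a=0$. Hence $\|\widetilde G\|\le C\|G\|(\|G\|+\|Y\|)$.

Now run the induction of Lemma \ref{L5.1}, with \eqref{ind} replaced by
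\[
B_j(\cdot+\alpha)^{-1}Ue^{F_0+\ldots+F_j}B_j=Ue^{G_j},\qquad
\|G_j\|_{\sigma_j}\le C_1\delta2^{-j\gamma}.
\]
Conjugating the full matrix $Ue^F$ by $B_{j+1}$ gives $e^{(\rho+a)J}+O(\delta2^{-j\gamma})$
on the real torus. So invariance of the rotation number again gives
$a=O(\delta2^{-j\gamma})$. Including the next term $F_{j+1}$ costs another
$O(\delta2^{-j\gamma})$ on the strip of width $\sigma_{j+1}$. For small $\delta$, these
constants are independent of $C_1$, so the induction closes. The transfer matrices are
therefore bounded on a set of energies of positive $d\rho$ measure, and we conclude as in
the proof of Theorem \ref{T1.1}(b).
\end{proof}

\end{document}
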